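\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\D}{\partial}
\newcommand{\W}{{\mathbf W}}
\renewcommand{\H}{{\mathcal H}}
\newcommand{\dH}{{\dot{\mathcal H}}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\tQ}{{\tilde Q}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\jt}{\langle t\rangle}

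\begin{document}

\title{Two dimensional gravity waves: global solutions at the scale invariant threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity waves in deep water with small and localized data. Ai, Ifrim and Tataru proved global existence and $t^{-1/2}$ decay when the surface has $\sigma>11/4$ derivatives in $L^2$ and its scaling derivative has $s=1/4$. We prove the same conclusions on the scale invariant line $\sigma+s=3$, for every $2<\sigma\le 11/4$. This gives the endpoint of their theorem, and for well localized data it lowers the regularity by $3/4$ of a derivative. The decay estimate fails below this line, and for $\sigma<2$ it fails regardless of the decay of the data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns a two dimensional, incompressible and irrotational fluid of infinite depth, whose free surface is subject to gravity and has no surface tension. Small localized disturbances of the rest state are known to exist for all time and to disperse. The question here is how smooth they need to be.

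The best answer so far is due to Ai, Ifrim and Tataru \cite{AIT2}, who require the surface to be in $H^\sigma$ with $\sigma>11/4$. By a formal comparison with the cubic NLS, they also argue that the natural hypothesis is the scale invariant one at $\sigma=11/4$. We reach this endpoint, and show that it is one point on a line of sharp thresholds along which the regularity can be lowered further. Stated informally, the outcome is:

\begin{theorem}
Small and localized data generate global solutions, with $t^{-\frac12}$ decay, as soon as the surface is in $H^\sigma$ for some $\sigma>2$. The decay estimate is false if $\sigma<2$.
\end{theorem}

There are three improvements over \cite{AIT2}:
\begin{enumerate}[label=\roman*)]
\item The endpoint $\sigma=11/4$ is included, with a scale invariant smallness condition.
\item Sobolev regularity can be traded for weighted regularity, with no loss, down to $\sigma>2$.
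\item The optimality of the threshold for the decay estimate is proved.
\end{enumerate}

\subsection{Holomorphic coordinates}
We use the formulation of Hunter, Ifrim and Tataru \cite{HIT}. The surface is parametrized conformally by $\zeta=\alpha+W(t,\alpha)$, and $Q$ is the trace of the complex velocity potential. Both $W$ and $Q$ are \emph{holomorphic}, meaning that they are fixed by the projector $P=\frac12(I-iH)$ onto negative frequencies. Set
\[
\W=W_\alpha,\qquad R=\frac{Q_\alpha}{1+\W},\qquad Y=\frac{\W}{1+\W},\qquad b=2\Re P[R(1-\bar Y)].
\]
With $D_t=\D_t+b\D_\alpha$ and $\bar P=I-P$, the water wave equations are
\begin{equation}\label{ww}
D_tW=\bar R-b,\qquad D_tQ=iW+\bar P|R|^2 .
\end{equation}
Differentiation gives a closed system for $(\W,R)$, whose second equation is
\begin{equation}\label{R-eq}
D_tR=i-i\,\frac{1+a}{1+\W},\qquad
a=2\Im P[R\bar R_\alpha]=\frac1{2\pi}\int\frac{|R(\alpha)-R(\alpha')|^2}{(\alpha-\alpha')^2}\,d\alpha' .
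\end{equation}

\subsection{Sobolev spaces and local well-posedness}
Let $\dH^s=\dot H^s\times\dot H^{s+\frac12}$ and $\H^s=\dH^0\cap\dH^s$. The local theory is expressed in terms of the control norms
\begin{gather*}
A=\|\W\|_{L^\infty}+\|Y\|_{L^\infty}+\||D|^{\frac12}R\|_{L^\infty\cap B^0_{\infty,2}},\qquad
A^\sharp=\||D|^{\frac14}\W\|_{L^4}+\||D|^{\frac34}R\|_{L^4},\\
A_{\frac14}=\|\W\|_{\dot B^{1/4}_{\infty,2}}+\|R\|_{\dot B^{3/4}_{\infty,2}} .
\end{gather*}

\begin{theorem}[\cite{AIT}]\label{t:local}
Let $s\ge\frac34$. The system for $(\W,R)$ is locally well-posed for data in $\H^s$ with $A$ small. The solution continues as long as $A$ stays small and $A_{1/4}\in L^2_t$. If in addition $A^\sharp$ stays bounded, then each norm $\|(\W,R)\|_{\dH^{s'}}$, $s'\ge0$, grows at most by a factor $C\exp(C\int A_{1/4}^2\,dt)$. The same is true of $\|(w,q-Rw)\|_{\dH^{1/4}}$ for solutions $(w,q)$ of the linearization of \eqref{ww}.
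\end{theorem}

\subsection{Global solutions and the main result}
The equations are invariant under
\begin{equation}\label{scaling}
(W,Q)\mapsto(\lambda^{-2}W,\lambda^{-3}Q)(\lambda t,\lambda^2\alpha).
\end{equation}
Accordingly, with $S=t\D_t+2\alpha\D_\alpha$, put $\mathfrak w=(S-2)W$ and $\mathfrak r=(S-3)Q-R\mathfrak w$. We measure solutions in the two norms of \cite{AIT2},
\begin{align*}
\|(W,Q)\|_{\mathcal{WH}^\sharp}&=\|(W,Q)\|_{\dH^{1/4}}+\|(\W,R)\|_{\dH^{\sigma-1}}+\|(\mathfrak w,\mathfrak r)\|_{\dH^{1/4}},\\
\|(\W,R)\|_X&=\||D|^{-\frac12}\W\|_{L^\infty}+\|R\|_{L^\infty}+A_{\frac14},
\end{align*}
and initial data in the norm
\[
\|(W,Q)\|_{\cD^{\sigma,s}}=\|(W,Q)\|_{\dH^{1/4}}+\|(\W,R)\|_{\dH^{\sigma-1}}+\|\alpha(\W,R)\|_{\dH^{1/4}\cap\dH^s}.
\]
The hypothesis of \cite{AIT2} is smallness in $\cD^{\sigma,1/4}$ for some $\sigma>11/4$.

\begin{theorem}\label{t:main}
Let $2<\sigma\le\frac{11}4$. There is $\eps_0(\sigma)>0$ such that, if
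\begin{equation}\label{data}
\|(W,Q)(0)\|_{\cD^{\sigma,3-\sigma}}\le\eps\le\eps_0,
\end{equation}
then the solution of \eqref{ww} is global and satisfies
\begin{align}
\|(\W,R)(t)\|_X&\lesssim\eps\jt^{-\frac12},\label{point}\\
\|(W,Q)(t)\|_{\mathcal{WH}^\sharp}&\lesssim\eps\jt^{C\eps^2}.\label{energy}
\end{align}
\end{theorem}

Since higher regularity propagates by Theorem~\ref{t:local}, the case $\sigma=11/4$ contains the main theorem of \cite{AIT2}. It also gives the scale invariant criterion singled out in the introduction of that paper.

\begin{corollary}
Suppose that at $t=0$
\[
\|(\W,R)\|_{\dH^{7/4}}\big(\|(W,Q)\|_{\dH^{1/4}}+\|\alpha(\W,R)\|_{\dH^{1/4}}\big)\le\eps^2\ll1 .
\]
Then the solution is global, and $A_{1/4}(t)\lesssim\eps|t|^{-1/2}$.
\end{corollary}

Indeed, \eqref{scaling} multiplies the two factors by $\lambda^{5/2}$ and $\lambda^{-5/2}$, so they can be made equal, and the conclusion is invariant. At the other end of the range, Theorem~\ref{t:main} applies whenever
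\[
\|(W,Q)\|_{\dH^{1/4}}+\|(\W,R)\|_{\H^{s}}+\|\alpha(\W,R)\|_{\H^1}\ll1\qquad\text{for some } s>1 .
\]

The study of this problem began with the almost global result of Wu \cite{Wu}. Global solutions were obtained at high regularity by Ionescu--Pusateri \cite{IP} and Alazard--Delort \cite{AD}, and then by Ifrim--Tataru \cite{IT}, building on \cite{HIT}. Wang \cite{Wang} allowed infinite energy. The paper \cite{AIT2} relaxed the assumptions at both low and high frequency; see \cite{IT-wp} for semilinear models. For three dimensional waves, which disperse faster, Ifrim--Pineau--Tataru \cite{IPT} have recently obtained rough global solutions with no localization.

The argument in \cite{AIT2} lets the energy grow like $t^{C\eps^2}$ at every frequency, and pays for this with the excess $\sigma-11/4$. On the line $\sigma+s=3$ there is no excess. We show instead that frequency $\lambda$ does not grow at all before the time $t_\lambda$ at which it reaches its asymptotic regime. Three ingredients are used:
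\begin{enumerate}[label=\roman*)]
\item A normal form in which low frequencies act on high frequencies only through two real coefficients. It combines Wu's coordinate \cite{Wu} with the good unknown of Alinhac and Alazard--M\'etivier \cite{AM}. The derivatives of these coefficients vanish on space resonances, in the language of \cite{GMS}, and are integrable in time.
\item Strichartz estimates up to time $t_\lambda$, which control the interaction of each frequency with itself. We also use a short time Strichartz estimate, in the spirit of \cite{BC,ABZ}.
\item Conservation of energy in thin sectors, which replaces the asymptotic equations along rays of \cite{LS,IT}.
\end{enumerate}

\subsection{On optimality}

\begin{proposition}\label{p:sharp}
Let $\frac14\le s\le\sigma$ and $\sigma+s<3$. Then \eqref{point} does not hold with a uniform constant for all Schwartz data of sufficiently small size $\eps$ in $\cD^{\sigma,s}$. If $\sigma<2$, the same is true for the norm $\|\langle\alpha\rangle^N(W,R)\|_{H^\sigma\times H^{\sigma-1/2}}$, for every $N$.
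\end{proposition}

\begin{proof}
Fix $0\ne\phi\in C_c^\infty(-\frac14,\frac14)$. For large $\lambda$ let
\[
\hat W_0(\xi)=\lambda^{-\sigma}\ell^{\frac12}\phi(\ell(\xi+\lambda)),\qquad \ell=\lambda^{\sigma-s-1}\ge\lambda^{-1}.
\]
Then $(W_0,0)$ is bounded in $\cD^{\sigma,s}$ uniformly in $\lambda$. As $\theta\to0$, the solution with data $(\theta W_0,0)$, divided by $\theta$, converges in every Sobolev norm and on every bounded time interval to the linear solution $W=\cos(t|D|^{1/2})W_0$. So \eqref{point} would give $\lambda^{5/4}t^{1/2}\|W(t)\|_{L^\infty}\lesssim1$. By stationary phase, for large $t$ the left side is $\gtrsim\lambda^2\|\hat W_0\|_{L^\infty}\approx\lambda^{(3-\sigma-s)/2}$, which is unbounded. For the second claim take $\ell=1$.
\end{proof}

This proposition is about the decay estimate; it does not say that rougher solutions break down. The part $\sigma\le2$ of the critical line, including $\sigma=2$, is not settled here.

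\section{An overview of the proof}

By time reversal we take $t\ge0$. The proof is a continuity argument in five steps.

\emph{1. The normal form.} In Section~\ref{s:nf} we replace $(W,Q)$ by one complex function $u$, which scales like $\W$ and solves a paradifferential equation with no quadratic terms.

\emph{2. Pointwise estimates.} In Section~\ref{s:boot} we state the bootstrap assumptions, reduce Theorem~\ref{t:main} to improving them, and derive their fixed time consequences.

\emph{3. Multilinear and Strichartz estimates.} In Section~\ref{s:multi} we show that the rate of growth at frequency $\lambda$ has a small integral over $[0,t_\lambda]$, and over each later dyadic time interval.

\emph{4. Energy estimates.} Section~\ref{s:ee} turns this into bounds for $u$ and $Su$. These give the sharp decay of frequency $\lambda$ for $t\le t_\lambda$.

\emph{5. Long time bounds.} Section~\ref{s:long} treats $t\ge t_\lambda$.

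\medskip
We write $\beta=\sigma-2\in(0,\frac34]$ and $\|\cdot\|_q$ for the spatial $L^q$ norm. The frequencies $\lambda,\mu,\nu$ are dyadic, and $f_\lambda=P_\lambda f$ is a Littlewood--Paley piece with real even symbol. Small and large constants are denoted by $c$ and $C$. The exponent $\kappa>0$ depends only on $\beta$, and may decrease from line to line. The exponent $\delta>0$ is fixed, and is much smaller than every $\kappa$. Implicit constants may depend on $\beta$ and $\delta$.

\section{The normal form}\label{s:nf}

In this section $W,R\in C_tH^\infty$, and $\|W\|_{\dot B^1_{\infty,1}}+\|R\|_{\dot B^{1/2}_{\infty,1}}$ is small.

\subsection{The change of coordinates}
Following Wu \cite{Wu}, we use the coordinate
\[
x=\alpha+2\Re W,\qquad\text{so that}\qquad\zeta=x-\bar W .
\]
From now on all quantities are functions of $(t,x)$, and $P,H,P_\lambda$ act in $x$. The projector in the variable $\alpha$ is renamed $\cP$, and holomorphic still means $\cP f=f$. Then $D_t=\D_t+\fb\D_x$, and \eqref{ww}, \eqref{R-eq} become
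\begin{equation}\label{ww-x}
D_tW=\fb-R,\qquad D_tQ=iW+\bar\cP|R|^2,\qquad D_tR=i-i(1+\fa)\bar\zeta_x,
\end{equation}
where $Q_x=R\zeta_x$, $Y=W_x/\zeta_x$, and
\begin{equation}\label{ab}
\fb=2\Re R-b=2\Re\cP[R\bar Y],\qquad 1+\fa=(1+a)(1-|Y|^2).
\end{equation}

Write $\Delta_yf(x)=f(x)-f(x-y)$, and define
\[
\cK_m(f_0,\dots,f_m)=\int f_0'(x-y)\prod_{j=1}^m\frac{\Delta_yf_j}{y}\,dy,\qquad
\cK f=\frac i\pi\sum_{m\ge1}\frac1m\cK_m(f,\bar W,\dots,\bar W).
\]
An integration by parts shows that the Cauchy integral of the surface is
\[
\mathfrak Hf=\frac1{\pi i}\,\mathrm{p.v.}\!\int\frac{(f\zeta_x)(x-y)}{\Delta_y\zeta}\,dy=-iHf+\cK f .
\]
It fixes holomorphic functions, so these satisfy
\begin{equation}\label{holo}
f=Pf+\tfrac12\cK f .
\end{equation}
By \eqref{ab}, $\fb-\bar RY$ is holomorphic. Hence $(I-\mathfrak H)\fb=[\bar R,\mathfrak H]Y$, which is Wu's formula for $\fb$.

Let $T_fg$ be the paraproduct with symbol $\varphi(\xi_1/\xi_2)$. Here $\varphi$ is smooth, real and even, equals $1$ on $[-\frac1{20},\frac1{20}]$, and is supported in $[-\frac1{10},\frac1{10}]$. Put
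\[
B(f,g)=\D_xT_fg-fg_x,\qquad \tQ=Q+T_R\bar W,\qquad\text{so that}\quad\tQ_x=R+B(R,\bar W).
\]
The normal form variables are
\begin{equation}\label{u-def}
\eta=\Im PW,\qquad\psi=\Re P\tQ,\qquad u=|D|\eta+i|D|^{\frac32}\psi .
\end{equation}
From \eqref{holo} and the real part of the formula for $\fb$ we obtain
\begin{equation}\label{fixed}
\begin{gathered}
W=2iP\eta+\tfrac12\cK W,\qquad R=2P\psi_x-PB(R,\bar W)+\tfrac12\cK R,\\
\fb=\Re\cK\fb+\Re\frac1{\pi i}\sum_{m\ge1}\cK_m(W,\bar R,\bar W,\dots,\bar W).
\end{gathered}
\end{equation}
We will solve this system by power series in $u$.

\subsection{Multilinear series}
Our multilinear forms are translation invariant and real linear in each argument. We split them according to which arguments are conjugated, and suppress this from the notation. If
\[
\sT(f_1,\dots,f_n)(x)=\int\prod_jf_j(x-y_j)\,dK(y),\qquad\text{we set}\qquad
[\sT]_\mu=\int(1+\mu|y|)^{\frac34}\,d|K|(y),
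\]
where $|y|=\max|y_j|$. This quantity controls all H\"older inequalities for $\sT$. It is submultiplicative under products and compositions, and $[\sT]_\mu\le(1+\mu/\mu')^{3/4}[\sT]_{\mu'}$.

The \emph{blocks} of a series $F(u)=\sum_{n\ge1}F^{(n)}(u,\dots,u)$ are the forms
\[
F_{\vec\lambda}=F^{(n)}(P_{\lambda_1}\cdot,\dots,P_{\lambda_n}\cdot);\qquad\text{we write}\quad\Lambda=\sum\lambda_j,\quad\ul=\min\lambda_j .
\]
We define two classes of series by
\[
F\in\cM^k:\quad[P_\lambda F_{\vec\lambda}]_{\min(\lambda,\ul)}\le C^n\Lambda^{-k},\qquad\qquad
F\in\cM^k_1:\quad[F_{\vec\lambda}]_{\ul}\le C^n\Lambda^{-k}.
\]
Then $\cM^k_1\subset\cM^k$, the projector $P$ preserves $\cM^k$, and $\cM^0_1\cdot\cM_1^k\subset\cM_1^k$ for $k\le0$. Summing over $\lambda\lesssim\Lambda$ shows that $\D_x\cM^k\subset\cM_1^{k-1}$.

Call an $m$-linear form $\sT$, $m\ge2$, \emph{tame} with constant $\|\sT\|$ if
\[
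[P_\lambda\sT(P_{\mu_1}\cdot,\dots,P_{\mu_m}\cdot)]_{\min(\lambda,\underline\mu)}\le\|\sT\|\,\frac{\mu_1\cdots\mu_m}{\max\mu_j}.
\]

\begin{lemma}\label{l:compose}
Let $\sT$ be tame, and $F_j\in\cM^{k_j}$ with $k_j\le1$. Then $\sT(F_1,\dots,F_m)\in\cM^k$, where $1-k=\sum(1-k_j)$. The constant for each block is at most $C^m\|\sT\|$ times the product of the constants for the blocks of the $F_j$.
\end{lemma}

\begin{proof}
Fix an output frequency $\lambda$, and blocks of the $F_j$ with frequency sums $\Lambda_j$. Decompose the output of the $j$-th block into frequencies $\mu_j\lesssim\Lambda_j$. We must bound
\[
\prod_j\Lambda_j^{-k_j}\ \sum_{\vec\mu}\Big(1+\frac{\min\Lambda_j}{\underline\mu}\Big)^{\frac34}\frac{\mu_1\cdots\mu_m}{\max\mu_j}.
\]
The largest frequency $\mu_i$ lies within a factor $Cm$ of $\lambda$ or of the second largest one. So it takes $O(\log m)$ values once the others are fixed. The sum over the others is geometric, and is at most $C^m\prod_{j\ne i}\min(\Lambda_j,\Lambda_i)\le C^m\Lambda^{-1}\prod_j\Lambda_j$. Finally, $\prod\Lambda_j^{1-k_j}\le\Lambda^{1-k}$.
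\end{proof}

\begin{lemma}\label{l:tame}
The forms $\cK_m$ are tame with constant $C^m$. The forms $B$ and
\[
\mathcal E(h,f,g)=h\,\D_xB(f,g)-B(hf_x,g)-B(f,hg_x)
\]
are also tame.
\end{lemma}

\begin{proof}
Let $f_j$ have frequency $\mu_j$, with $\mu_1=\max_{j\ge1}\mu_j$. Write
\[
\cK_m=f_1\,\mathcal Cf_0'-\mathcal C(f_1f_0'),\qquad
\mathcal Cg=\mathrm{p.v.}\!\int g(x-y)\prod_{j\ge2}\frac{\Delta_yf_j}y\,\frac{dy}y .
\]
Since $\Delta_yf/y=\int_0^1f'(x-sy)\,ds$, we have $\mathcal Cg=\pi Hg\prod_{j\ge2}f_j'$ whenever the frequency of $g$ exceeds the sum of the others. In particular $\cK_m=0$ if $\mu_0\ge Cm\mu_1$. It therefore suffices to bound both terms by $C^m$, regarding $f_1$ and the $f_j'$, $j\neq1$, as inputs. For $m=1$ this is clear.

For $m\ge2$ let $\mu=\max_{j\ge2}\mu_j$, and split $g=f_0'$ or $g=f_1f_0'$ smoothly at frequency $Cm\mu$. For the high part we use the formula above. There $H$ acts at a single dyadic frequency, namely $\mu_0$ or the output frequency. For the low part we estimate the integral directly. When $|y|\le\mu^{-1}$, we subtract from the coefficient of $dy/y$ its value at $y=0$, which leaves a form of norm $C^m\mu|y|$. When $|y|\ge\mu^{-1}$, the factor with frequency $\mu$ gains $(\mu|y|)^{-1}$, while the weight costs $(\mu|y|)^{3/4}$. Both integrals converge.

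The symbol $\mathsf b(\xi_1,\xi_2)$ of $B$ is homogeneous of degree one and smooth away from the origin. It equals $i\xi_1$ for $|\xi_1|\ll|\xi_2|$ and $-i\xi_2$ for $|\xi_2|\ll|\xi_1|$. So $B$ is tame. The symbol of $\mathcal E$ is
\[
i\xi_1\big(\mathsf b(\xi_1,\xi_2)-\mathsf b(\xi_1+\xi_0,\xi_2)\big)
\]
plus a similar term with the roles of $\xi_1,\xi_2$ exchanged. The displayed term vanishes if $\mu_1\gg\mu_0+\mu_2$. If $\mu_2\gtrsim\mu_0+\mu_1$, it is $\xi_0\xi_1$ times a bounded symbol which is smooth on the scale $\mu_2$. If $\mu_0\gtrsim\mu_1+\mu_2$, each of its two halves has norm $O(\mu_1\mu_2)$.
\end{proof}

By a \emph{plane wave} we mean a function $u=\gamma e^{i\xi x}$ with $\gamma\in\mathbb C$ and $\xi\ne0$.

\begin{proposition}\label{p:series}
The following functions are given by convergent series in $u$:
\[
W\in\cM^1,\qquad R,\fb\in\cM^{\frac12},\qquad\fa\in\cM^0_1,\qquad D_t\fa\in\cM_1^{-\frac12}.
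\]
The series $\fb$, $\fa$, $D_t\fa$ have no linear terms. The quadratic blocks of $P_\mu\fb$, $P_\mu\fa$ and $D_t\fa$ vanish on plane waves.
\end{proposition}

\begin{proof}
By the two lemmas, the formal solution of \eqref{fixed} satisfies the required bounds with constants majorized by the Taylor coefficients of the solution of $f=Cz+\sum_{m\ge2}C^mf^m$. This solution is analytic near $z=0$. Tame forms map $\dot B^k_{\infty,1}\times(\dot B^1_{\infty,1})^{m-1}$ to $\dot B^k_{\infty,1}$ for $k=\frac12,1$. So small solutions of \eqref{fixed} are unique in these spaces, and the series do represent $W,R,\fb$. It follows that $W_x,Y\in\cM_1^0$. Also $b_x$, $D_tW_x=\fb_x\bar\zeta_x-R_x$ and $D_tY$ lie in $\cM_1^{-1/2}$.

By \eqref{R-eq},
\[
a=\frac1{2\pi}\int\frac{\Delta_yR\,\Delta_y\bar R}{y^2}\,G_y\,dy,\qquad G_y=\frac{\alpha_x(x-y)}{(\Delta_y\alpha/y)^2},\qquad\alpha_x=1-2\Re W_x .
\]
For a given block and fixed $y$, we use the norm $[\cdot]_{\mu_y}$ with $\mu_y=\min(\ul,|y|^{-1})$. This costs a factor $(1+\ul|y|)^{3/4}$. In this norm the blocks of $G_y$ are $O(C^n)$. For a block of $F\in\cM^k$ with frequency sum $\Lambda_1$,
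\[
[\Delta_yF]_{\mu_y}\le C^n\Lambda_1^{-k}\sum_{\mu\lesssim\Lambda_1}\min(1,\mu|y|)(1+\mu_y/\mu)^{\frac34}\le C^n\Lambda_1^{-k}\log(1+\Lambda_1|y|).
\]
Moreover, for $\ul\le\Lambda_1\le\Lambda_2$,
\[
\int(1+\ul|y|)^{\frac34}\log(1+\Lambda_1|y|)\log(1+\Lambda_2|y|)\frac{dy}{y^2}\lesssim\Lambda_1\log^2(2+\Lambda_2/\Lambda_1)\lesssim(\Lambda_1\Lambda_2)^{\frac12}.
\]
Hence $a$, $\fa$ and $D_tR$ lie in $\cM_1^0$. Next we differentiate the integral in \eqref{R-eq}, moving both points with the flow. This replaces one factor $R$ by $D_tR$, or else replaces $G_y$ by an expression which is linear in $b_x(x-y)$ and $\Delta_yb/y$. The same bounds give $D_ta\in\cM_1^{-1/2}$, and then $D_t\fa\in\cM_1^{-1/2}$.

The leading terms of the two coefficients are
\begin{equation}\label{quad}
\fb^{(2)}=2\Re P[R\bar W_x],\qquad\fa^{(2)}=2\Im P[R\bar R_x]-|W_x|^2,
\end{equation}
where $W,R$ stand for their linear parts. For a plane wave, $W$ is a multiple of $e^{-i|\xi|x}$, and
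\begin{equation}\label{plane}
R=\mathrm{sgn}(\xi)\,|\xi|^{-\frac12}W_x .
\end{equation}
So the expressions \eqref{quad} are constant in $x$, and are unchanged by the linear flow $u\mapsto e^{-it|D|^{1/2}}u$. The projectors $P_{\lambda_j}$ multiply a plane wave by real constants, so the last claim follows.
\end{proof}

We record one more consequence of \eqref{quad}. Let $\uu_\mu$ denote any smooth multiplier of order zero applied to $u_\mu$ or $\bar u_\mu$. Since $2\Re PG=\Re G+H\Im G$, a block of $\fb^{(2)}$ with frequencies $\mu\le\nu$ is a finite sum of terms
\begin{equation}\label{products}
\nu^{-\frac12}\uu_\mu\uu_\nu\qquad\text{and, only if }\mu\approx\nu,\qquad H\Im G .
\end{equation}
Here $G$ is a block of $R\bar W_x$, and is itself a sum of products of the first kind. The blocks of $\fa^{(2)}$ have the same structure, without the factor $\nu^{-1/2}$.

\subsection{The paradifferential equation}
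For $w=|D|w_1+i|D|^{3/2}w_2$ with $w_1,w_2$ real, put
\[
\cT w=\cT_{\fb,\fa}w=|D|\D_xT_\fb w_1+i|D|^{\frac32}(T_\fb\D_xw_2+T_\fa w_1).
\]

\begin{proposition}\label{p:nf}
The function $u$ solves
\begin{equation}\label{u-eq}
(\D_t+i|D|^{\frac12}+\cT)u=N(u),
\end{equation}
where the series $N$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $[P_\lambda N_{\vec\lambda}]_{\min(\lambda,\ul)}\le C^n\lambda^{1/2}$.
\item $N$ starts at cubic order. For $n=3$, the bound (i) improves by a factor $\min(1,\lambda/\ul)^{1/2}$.
\item $N_{\vec\lambda}=0$ if one input frequency exceeds $C$ times the sum of the others.
\item The symbols of $N$ are purely imaginary.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $N=|D|F_1+i|D|^{3/2}F_2$, where
\[
F_1=\eta_t+\D_xT_\fb\eta-|D|\psi,\qquad F_2=\psi_t+T_\fb\psi_x+\eta+T_\fa\eta .
\]

(i) Since $f_t+\D_xT_\fb f=D_tf+B(\fb,f)$ and $|D|\psi=-\Im P\tQ_x$,
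\begin{align*}
F_1&=\Im P\big(\fb+B(R,\bar W)+B(\fb,W)\big),\\
\D_xF_2&=\Re P\big(D_t\tQ_x+B(\fb,\tQ_x)\big)+\D_x(\eta+T_\fa\eta),\\
D_t\tQ_x&=D_tR+B(D_tR,\bar W)+B(R,D_t\bar W)+\mathcal E(\fb,R,\bar W).
\end{align*}
By Lemma~\ref{l:compose} and Proposition~\ref{p:series}, $F_1\in\cM^{1/2}$ and $\D_xF_2\in\cM^0$. This gives (i). It also gives the improvement in (ii) for the contribution of $F_1$.

(ii) The quadratic part of $F_1$ is $\Im P(\fb^{(2)}-R\bar W_x)=0$. For $F_2$ we use $\psi_t+\eta=\Re P(\tQ_t-iW)$, where by \eqref{ww-x}
\[
\tQ_t-iW=-\cP|R|^2-R\bar W_t+T_R\bar W_t+T_{R_t}\bar W .
\]
At quadratic order the right side has only positive frequencies, so $P$ annihilates it.

Now take a cubic block with $\lambda\ll\ul$. In a paraproduct with output frequency $\lambda$ both factors have frequency $\lesssim\lambda$, and one of them is linear in $u$. So no paraproduct contributes, either here or in the definition of $F_2$. Since $\cP=P+[P,2\Re W]\D_x+O(W^2)$, two kinds of products remain, up to projections. The first is a linear term of $R$ times a quadratic term of $R$ or $\fb$. The second is $W$ times $\D_x|R|^2$. In both, the two factors have comparable frequencies $\gtrsim\ul$. Hence the block of $P_\lambda F_2$ has norm $O(\ul^{-1})$, which is enough.

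(iii) We compare with the linearized equations, in a form that goes back to \cite{Lannes}. Let a dot denote the derivative, at fixed $(t,x)$, along a family of solutions. Put
\[
\mathfrak n=\Im(\bar\zeta_x\dot\zeta)=\Im(\zeta_x\dot W),\qquad r=\dot Q-R\dot\zeta .
\]
By \eqref{ww-x} we have $\zeta_t=\bar R-\fb\zeta_x$, as well as
\[
\Im(\bar\zeta_x\zeta_t)=-\Im Q_x,\qquad\Re(Q_t-R\zeta_t)+\tfrac12|R|^2+\Im\zeta=0 .
\]
Differentiating these two identities, and using $r_x=\zeta_x\dot R-R_x\dot\zeta$, gives
\begin{equation}\label{lin}
\mathfrak n_t+(\fb\mathfrak n)_x+\Im r_x=0,\qquad D_t\Re r+(1+\fa)\mathfrak n=0 .
\end{equation}
The functions $r$ and $\dot W-Y\dot\zeta$ are holomorphic, being traces of variations taken at a fixed point of the fluid. So they satisfy \eqref{holo}. All these identities hold for arbitrary small smooth data, and $u$ is an invertible linear function of the data to first order. Hence they hold term by term as Taylor series in $(u,\dot u)$.

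Write $\equiv$ for equality modulo terms whose symbols are supported where the frequency of $\dot u$ is at most $C$ times the sum of the absolute values of the other frequencies. This relation is preserved by multipliers, by multiplication with series in $u$, and by differentiation along the flow, with the same $C$. If $f$ is linear in $\dot u$ and $g$ is a series in $u$, then
\[
\cK f\equiv0,\qquad P(gf)\equiv gPf,\qquad T_gf\equiv gf,\qquad T_fg\equiv0 .
\]
Thus $r\equiv Pr\equiv P\dot{\tQ}$, so that $\Re r\equiv\dot\psi$ and $-\Im r_x\equiv|D|\dot\psi$. Likewise $\bar P\dot W\equiv-Y\overline{P\dot W}$, which gives
\[
\mathfrak n\equiv\Im\big((\zeta_x+\bar W_x)P\dot W\big)=\dot\eta .
\]
Now \eqref{lin} says exactly that $\dot F_1\equiv\dot F_2\equiv0$. Taking the forms $N^{(n)}$ symmetric, this is (iii).

(iv) The map $(W,Q)\mapsto(-\bar W,-\bar Q)(-t,-x)$ is a symmetry of the equations. It reflects $\fa$ and $\fb$, and sends $u$ to $\bar u(-t,-x)$. Hence $N(u^*)=-N(u)^*$, where $u^*(x)=\bar u(-x)$. Since $u\mapsto u^*$ conjugates the Fourier transform, (iv) follows.
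\end{proof}

If $u$ solves \eqref{u-eq}, then so does $u(e^st,e^{2s}x)$. Hence $v=(t\D_t+2x\D_x)u$ solves
\begin{equation}\label{v-eq}
(\D_t+i|D|^{\frac12}+\cT)v=N':=\dot N-\cT_{\dot\fb,\dot\fa}u .
\end{equation}
Here and below, the dot denotes the derivative of a series in the direction $v$.

\section{The bootstrap and the pointwise estimates}\label{s:boot}

\subsection{The bootstrap assumptions}

\begin{lemma}\label{l:data}
Under \eqref{data}, at $t=0$ we have $\|u_\lambda\|_2+\|v_\lambda\|_2\lesssim\eps\lambda^{1/2}$ for $\lambda\le1$, and
\[
\sum_{\lambda\ge1}\lambda^{2+2\beta}\|u_\lambda\|_2^2+\lambda^{-2\beta}\|v_\lambda\|_2^2\lesssim\eps^2 .
\]
\end{lemma}

\begin{proof}
The function $\W$ is $O(\eps)$ in $H^{1+\beta}$. So $1+\W$, $x_\alpha$ and their inverses are multipliers on $\dot H^{\pm1/4}$, and on $H^s$ for $0\le s\le1+\beta$. In particular $\|R\|_{\dot H^{-1/4}}\approx\|Q\|_{\dot H^{3/4}}$. Bi-Lipschitz maps preserve $\dot H^s$ for $0\le s\le1$. Using the chain rule and $x=\alpha+2\Re W$, we find that the following norms, taken in $x$, are $O(\eps)$:
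\[
W\in\dot H^{\frac14}\cap\dot H^{2+\beta},\quad R\in H^{\frac32+\beta},\quad
xW_x\in\dot H^{\frac14}\cap\dot H^{1-\beta},\quad xR_x\in\dot H^{-\frac14}\cap\dot H^{\frac12-\beta}+H^1 .
\]
Since $B$ is tame and $W_x,R_x\in\dot B^0_{\infty,1}$, we have $B(R,\bar W)\in H^{3/2+\beta}$. Next,
\[
x\D_xB(R,\bar W)=B(xR_x,\bar W)+B(R,x\bar W_x)-B(R,\bar W).
\]
In the first two terms, the interactions in which the weighted factor has much higher frequency inherit the bounds of that factor. By Bernstein's inequality, the remaining interactions contribute $O(\eps^2\langle\lambda\rangle^{-1})$ in $L^2$ at frequency $\lambda$. The lemma now follows from \eqref{u-def}.
\end{proof}

Choose a frequency envelope \cite{Tao} for the sum in the lemma. This is a sequence $c_\lambda$, $\lambda\ge1$, with $c_1\approx1$, $\sum c_\lambda^2\lesssim1$ and $c_\lambda/c_\mu\le\max(\lambda/\mu,\mu/\lambda)^\delta$, such that each summand is $\lesssim\eps^2c_\lambda^2$. We use the weights
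\[
\begin{array}{c|ccccc}
 & e_\lambda & l_\lambda & k_\lambda=l_\lambda/e_\lambda & d_\lambda=\lambda^{\frac14}(e_\lambda l_\lambda)^{\frac12} & t_\lambda=k_\lambda^2\lambda^{-\frac12}\\ \hline
\lambda\ge1 & c_\lambda\lambda^{-1-\beta} & c_\lambda\lambda^\beta & \lambda^{1+2\beta} & c_\lambda\lambda^{-1/4} & \lambda^{3/2+4\beta}\\
\lambda<1 & \lambda^{3/8} & \lambda^{3/8} & 1 & \lambda^{5/8} & \lambda^{-1/2}
\end{array}
\]
together with $g_\lambda=(1+t/t_\lambda)^\delta$ and $q_\lambda=\min(\lambda,\lambda^{-\beta})$. Note that
\begin{equation}\label{ratio}
\rho(\mu,\lambda):=\frac{l_\mu g_\mu}{l_\lambda g_\lambda}\lesssim
\begin{cases}(\mu/\lambda)^{7/8},&\mu\ge\lambda,\\(\mu/\lambda)^{\beta/4},&\mu\le\lambda.\end{cases}
\end{equation}
With $\eps_1=C_1\eps$, the bootstrap assumptions on an interval $[0,T_*]$ are
\begin{equation}\label{boot}
\|u_\lambda\|_2\le\eps_1e_\lambda,\qquad\|v_\lambda\|_2\le\eps_1l_\lambda g_\lambda,\qquad\|u_\lambda\|_\infty\le\eps_1d_\lambda\jt^{-\frac12}.
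\end{equation}

\begin{proposition}\label{p:boot}
Assume \eqref{data} and \eqref{boot}, with $\eps$ small depending on $C_1$. Then \eqref{boot} holds with $\eps_1$ replaced by $C\eps$, where $C$ does not depend on $C_1$ or $T_*$.
\end{proposition}

When we estimate a series, we single out at most three inputs and sum the others in $L^\infty$. Each of these contributes $C\eps_1\jt^{-1/2}$. This geometric factor absorbs $C^n$ and all powers of $n$. We therefore allow comparisons between frequencies to depend polynomially on $n$.

As a first example, let $F\in\cM^{1/2}$ have no linear term. Then $\|P_\mu F\|_\infty\lesssim\eps_1^2\jt^{-1}\langle\mu\rangle^{-1/2}$. Placing one input in $L^2$ also gives $\|P_\mu F\|_\infty\lesssim\eps_1^2\mu^{1/2}$. Hence
\begin{equation}\label{crude}
\|F\|_\infty\lesssim\eps_1^2\,\frac{\log(2+t)}{\jt};\qquad\text{likewise}\quad
\|\fa\|_\infty\lesssim\frac{\eps_1^2}{\jt},\quad\|P_\lambda N\|_2\lesssim\frac{\eps_1^3}{\jt}\langle\lambda\rangle^{\frac12}e_\lambda .
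\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}, given Proposition~\ref{p:boot}]
Data with $\hat W,\hat R\in C_c^\infty(-\infty,0)$, in the variable $\alpha$, are dense. Uniform bounds pass to the limit by Theorem~\ref{t:local}. So we consider only such data, for which $W,R\in C_tH^\infty$ as long as the solution exists.

The norms of $u$ in \eqref{boot} are then continuous in time. For $v$ we use the bounds $\cB,\Theta_\lambda\lesssim1$ of Section~\ref{s:multi}, whose proofs are linear in $v$, and the energy inequality \eqref{ee}. These apply equally to the difference quotients $s^{-1}(u(e^st,e^{2s}x)-u)$. By Gronwall's inequality, $\sup_\lambda\|v_\lambda\|_2/(l_\lambda g_\lambda)$ is locally bounded, and by \eqref{ee} it is equivalent to a continuous function of $t$. The smallness required in Section~\ref{s:nf} is recovered from \eqref{boot} by Proposition~\ref{p:series}. A continuity argument now gives \eqref{boot}, with $\eps_1\lesssim\eps$, on the whole interval of existence.

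For $F\in\cM^k$, $k\ge0$, it follows that $\|P_\lambda F\|_\infty\lesssim\eps\jt^{-1/2}\sum_{\nu\ge\lambda}\nu^{-k}d_\nu$. We combine this with \eqref{crude}, applied to the nonlinear part of $R$. Thus the norms
\[
W\in\dot C^{\frac38}\cap\dot C^{\frac34},\qquad W_x\in L^\infty\cap\dot B^{\frac14}_{\infty,2},\qquad R\in L^\infty\cap\dot B^{\frac34}_{\infty,2}
\]
are $O(\eps\jt^{-1/2})$. These norms are described by first differences, so they are preserved when we return to the variable $\alpha$. Since $\W=W_x/(1-2\Re W_x)$, we obtain \eqref{point}. The $X$ norm controls $A$ and $A_{1/4}$, so the solution is global.

Finally, \eqref{point} holds for all the data $h(W,Q)(0)$, $0\le h\le1$. In \cite[Section 3]{AIT2} it is shown that this property, together with the energy bounds in Theorem~\ref{t:local}, implies \eqref{energy}. That argument does not use the condition $\sigma>11/4$.
\end{proof}

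From now on we assume \eqref{boot}.

\subsection{Fixed time bounds}
Let $\Omega(\xi)=|\xi|^{1/2}$ and $L=x-t\Omega'(D)$. The symbol of $L$ vanishes at $\xi_x=\mathrm{sgn}(x)\,t^2/(4x^2)$. Thus frequency $\lambda$ is carried by the region $|x|\approx r_\lambda$, where
\[
r_\lambda=t\lambda^{-\frac12}.
\]
Bounds of the following type are standard; compare \cite{HIT,IT-wp}.

\begin{lemma}\label{l:fixed}
Let $U$ have frequency $|\xi|\approx\lambda$, and set $\ell=\|U\|_2+\lambda\|LU\|_2$.
\begin{enumerate}[label=\alph*)]
\item $\|U\|_\infty\lesssim t^{-1/2}\lambda^{1/4}(\ell\|U\|_2)^{1/2}$.
\item $|U(x)|\lesssim\ell/t$ unless $|x|\approx r_\lambda$. For $r\ge Cr_\lambda$ and $2\le q\le\infty$, we have $\lambda^{\frac12+\frac1q}\|U\|_{L^q(|x|\ge r)}\lesssim\ell/r$.
\item If $|m^{(j)}|\le\lambda^{-j}$ for $j\le2$, then $|m(D)U(x)-m(\xi_x)U(x)|\lesssim\ell/t$. In particular,
\begin{equation}\label{freeze}
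|U(x+y)-e^{i\xi_xy}U(x)|\lesssim(1+\lambda|y|)^{\frac14}\,(\ell/t)^{\frac18}\,\|U\|_\infty^{\frac78}.
\end{equation}
\item If $x,x'$ have the same sign and size $\approx r_\lambda$, then $\big||U(x)|-|U(x')|\big|\lesssim(1+\lambda|x-x'|)^{1/2}\ell/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=e^{-it\Omega(D)}f$, so that $\|xf\|_2=\|LU\|_2$. Part a) follows from the dispersive bound $\|U\|_\infty\lesssim t^{-1/2}\lambda^{3/4}\|f\|_1$.

For b) and c), integrate by parts once in $\int e^{i\Phi}\hat f\,d\xi$, where $\Phi=x\xi-t\Omega(\xi)$. Unless $\xi_x$ is comparable to $\xi$ and has the same sign, $|\Phi'|\gtrsim|x|+r_\lambda$. This gives the pointwise bounds in b). For $q=2$, expand $1/\Phi'=x^{-1}\sum_j(t\Omega'/x)^j$ and use Plancherel's theorem; the other $q$ follow by interpolation. In c), the amplitude $\mathsf a=(m(\xi)-m(\xi_x))/\Phi'$ satisfies $|\mathsf a|+\lambda|\mathsf a'|\lesssim r_\lambda^{-1}$. Taking $m=e^{i\xi y}$ gives the bound $(1+\lambda|y|)^2\ell/t$, and interpolation with the trivial bound gives \eqref{freeze}.

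For d), by c) we may discard the frequencies of $U$ whose sign is opposite to that of $x$. Then $|\D_x|U||\le|(|D|-|\xi_x|)U|$. The identity
\[
x^2(|D|-|\xi_x|)U=(x+t\Omega'(D))L|D|U+it\Omega''(D)|D|U
\]
bounds this by $\lambda^{1/2}\ell/t$ in $L^2(|x|\approx r_\lambda)$, and d) follows by Cauchy--Schwarz.
\end{proof}

By \eqref{u-eq}, $2L\D_xu=v-t(N-\cT u)$. We have $\lambda\log(2+t)+\langle\lambda\rangle^{1/2}\lesssim k_\lambda g_\lambda$, so \eqref{crude} gives
\begin{equation}\label{L}
\|u_\lambda\|_2+\lambda\|Lu_\lambda\|_2\lesssim\|v_\lambda\|_2+\|u_{\approx\lambda}\|_2+\eps_1^3l_\lambda g_\lambda\lesssim\eps_1l_\lambda g_\lambda .
\end{equation}
Thus Lemma~\ref{l:fixed} applies to $u_\lambda$ with $\ell\lesssim\eps_1l_\lambda g_\lambda$. The resulting size estimates also hold for $\uu_\lambda$.

\subsection{The frequency localized equation}
The size of the coefficients is measured by
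\[
\cB(t)=\|D_t\fa\|_\infty+\sum_\mu\big(\mu\|\fb_\mu\|_\infty+\mu^{\frac12}\|\fa_\mu\|_\infty\big).
\]
If $(\D_t+i|D|^{1/2}+\cT)w=f$, then
\begin{equation}\label{local}
D_tw_\lambda+i|D|^{\frac12}(w_\lambda+\fa\Re w_\lambda)=f_\lambda+O_{L^2}(\cB\|w_{\approx\lambda}\|_2).
\end{equation}
Indeed, the pieces $\fb_\mu,\fa_\mu$ with $\mu\ll\lambda$ enter the error through commutators, which gain $\mu/\lambda$. Those with $\mu\gtrsim\lambda$ are estimated term by term. With the same error, $|D|^{1/2}(\fa\Re w_\lambda)$ may be replaced by $\fa|D|^{1/2}\Re w_\lambda$.

\section{Multilinear and Strichartz estimates}\label{s:multi}

For $T\ge1$ let $I_T=[T,2T]\cap[0,T_*]$. A function of $t$ is \emph{negligible} if its integral over each $I_T$ is $\lesssim\eps_1^2T^{-\kappa}$. We fix the exponent $p$ and the functions $m_\nu$ by
\[
\frac1p=\frac12-\frac\beta{16},\qquad m_\nu(t)=\nu^{\frac12+\frac1p}\|u_\nu(t)\|_p .
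\]
By Bernstein's inequality, $\nu^{1/2}\|u_\nu\|_\infty\lesssim m_\nu\lesssim\eps_1q_\nu$.

The dispersive bound and a change of frame give the usual Strichartz estimate. If $w$ has frequency $\lambda$ and $(\D_t+b_0(t)\D_x+i|D|^{1/2})w=f$ with $b_0$ real, then
\begin{equation}\label{str}
\|w\|_{L^4L^\infty}\lesssim\lambda^{\frac38}\big(\|w(t_0)\|_2+\|f\|_{L^1L^2}\big).
\end{equation}

\subsection{A short time Strichartz estimate}

\begin{lemma}\label{l:short}
We have $\int_{I_T}m_\lambda\,dt\lesssim\eps_1q_\lambda T^{1-\kappa}$.
\end{lemma}

\begin{proof}
Interpolating with $\lambda\|u_\lambda\|_2\lesssim\eps_1q_\lambda$, it suffices to show that
\[
\lambda^{\frac12}\|u_\lambda\|_{L^2(I_T;L^\infty)}\lesssim\eps_1q_\lambda T^{\frac12-\frac1{64}}.
\]
If $T\ge\lambda^4$ this follows from \eqref{boot}. Otherwise, divide $I_T$ into intervals $J$ of length $\tau=\lambda^{-1/2}T^{1/16}\le\lambda^{-1/4}$. By Proposition~\ref{p:series}, $\cB\lesssim\eps_1\sum m_\nu\lesssim\eps_1^2$. So \eqref{crude} and \eqref{local} give
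\[
(D_t+i|D|^{\frac12})u_\lambda=f,\qquad\|f\|_{L^1(J;L^2)}\lesssim\eps_1e_\lambda\tau(1+\lambda^{\frac12}/T)\lesssim\eps_1e_\lambda .
\]

Let $r=\lambda^{-3/4}$, and let $X_j(t)$ be the integral curves of $\fb$ through the points $jr$ at the left endpoint of $J$. Their spacing stays comparable to $r$ on $J$. Put $\chi_j=\chi((x-X_j)/r)$, where $\chi\in C_c^\infty$ equals $1$ on a large interval. Let $w_j=\tilde P_\lambda(\chi_ju_\lambda)$, with $\tilde P_\lambda$ a fattened projector. Since $\lambda r\ge1$, we have $\|u_\lambda\|_\infty\lesssim\sup_j\|w_j\|_\infty$. Moreover,
\[
(\D_t+X_j'\D_x+i|D|^{\frac12})w_j=\tilde P_\lambda\Big(\chi_jf+\chi_j(\fb(X_j)-\fb)\D_xu_\lambda+i[|D|^{\frac12},\chi_j]u_\lambda\Big).
\]
In $\ell^2_jL^2$, the last two terms are bounded by $(\lambda r+\lambda^{-1/2}r^{-1})\|u_\lambda\|_2\lesssim\tau^{-1}\eps_1e_\lambda$. We apply \eqref{str} and sum the squares in $j$. This gives $\|u_\lambda\|_{L^2(J;L^\infty)}\lesssim\tau^{1/4}\lambda^{3/8}\eps_1e_\lambda$. Summing over the $O(T/\tau)$ intervals completes the proof.
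\end{proof}

\subsection{Transversal interactions and null forms}
For $\mu\ll\nu$ define
\[
Z_{\mu,\nu}(t)=\nu^{\frac12+\frac1p}\sup_y\varpi(y)\|u_\mu(\cdot-y)u_\nu\|_p,\qquad
\varpi(y)=\begin{cases}1,&|y|\le cr_\mu,\\(1+\mu|y|)^{-\frac{17}{32}},&|y|>cr_\mu.\end{cases}
\]

\begin{lemma}\label{l:trans}
We have $\int_{I_T}Z_{\mu,\nu}\,dt\lesssim\eps_1^2(d_\mu q_\nu/T)^\kappa$. In particular $\sum_{\mu\ll\nu}Z_{\mu,\nu}$ is negligible. The same holds with $\uu_\mu,\uu_\nu$ in place of $u_\mu,u_\nu$.
\end{lemma}

\begin{proof}
Let $|y|\le cr_\mu$. We apply Lemma~\ref{l:fixed}b) to $u_\mu$ where $|x|\le cr_\mu$, and to $u_\nu$ where $|x|\ge cr_\mu$. Since $g_\mu,g_\nu\lesssim t^\delta$, these $y$ contribute
\[
\lesssim\eps_1t^{\delta-1}l_\mu m_\nu+\eps_1d_\mu t^{-\frac12}\min\big(m_\nu,\ \eps_1t^{\delta-1}l_\nu\mu^{\frac12}\big)
\lesssim\eps_1t^{\delta-1}\big(l_\nu m_\nu+(\eps_1l_\nu m_\nu)^{\frac12}\big).
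\]
Here we used $d_\mu\mu^{1/4}\lesssim1$. The remaining $y$ contribute
\[
\lesssim(t\mu^{\frac12})^{-\frac{17}{32}}\eps_1d_\mu t^{-\frac12}m_\nu\lesssim\eps_1^2t^{-\frac{33}{32}}.
\]
As $l_\nu q_\nu\lesssim1$, Lemma~\ref{l:short} shows that $\int_{I_T}Z_{\mu,\nu}\,dt\lesssim\eps_1^2T^{-\kappa}$. It remains to interpolate with the trivial bound $\eps_1^2Td_\mu q_\nu$.
\end{proof}

\begin{lemma}\label{l:B}
The function $\cB$ is $O(\eps_1^2)$ and negligible.
\end{lemma}

\begin{proof}
After summation over the output frequency, each block appearing in $\cB$ has size $\Lambda^{1/2}$. The terms of order $n$ therefore contribute $(C\eps_1\jt^{-1/2})^{n-1}\sum m_\nu$. This gives the first claim, and by Lemma~\ref{l:short} it is negligible for $n\ge3$. A quadratic block with inputs $\mu\ll\nu$ has output frequency $\approx\nu$, and contributes $O(Z_{\mu,\nu})$ by Bernstein's inequality.

There remain the quadratic blocks with both inputs $\approx\nu$. In these, $u$ may be replaced by $U=u_{\approx\nu}$. Fix $x$, and replace $U(x-y_j)$ in the kernel representation by the plane wave $e^{-i\xi_xy_j}U(x)$. By Proposition~\ref{p:series}, the result is zero. We bound the error using \eqref{freeze}. At output frequency $\mu$ the weight in \eqref{freeze} costs $(\nu/\mu)^{1/4}$, while the definition of $\cB$ gains at least $(\mu/\nu)^{1/2}$. Since $\nu^{1/2}\|U\|_\infty^2\lesssim\eps_1^2/t$, these blocks contribute
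\[
\lesssim\nu^{\frac12}\|U\|_\infty^{\frac{15}8}(\eps_1l_\nu t^{\delta-1})^{\frac18}\lesssim(\eps_1^2/t)^{\frac78}(\eps_1l_\nu m_{\approx\nu}t^{\delta-1})^{\frac18}.
\]
By Lemma~\ref{l:short}, the integral over $I_T$ is $\lesssim\eps_1^2T^{-\kappa}$. Interpolation with the trivial bound $\eps_1^2Tq_\nu$ allows us to sum in $\nu$.
\end{proof}

\subsection{Bounds on the source terms}
Define the rate of growth at frequency $\lambda$ by
\[
\Theta_\lambda(t)=\frac{\|P_\lambda N\|_2}{\eps_1e_\lambda}+\frac{\|P_\lambda N'\|_2}{\eps_1l_\lambda g_\lambda}.
\]

\begin{proposition}\label{p:source}
We have $\Theta_\lambda\lesssim\eps_1^2$. For $t\ge1$, up to a function which is negligible uniformly in $\lambda$,
\begin{equation}\label{Theta}
\Theta_\lambda\lesssim\eps_1^2q_\lambda^\kappa\,t^{-1}+1_{\lambda\ge1}\ \eps_1t^{-\frac12}\sum_{\nu\gtrsim\lambda}\nu^{\frac12}d_\nu\|u_\nu\|_\infty .
\end{equation}
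In particular $\int_{I_T}\Theta_\lambda\,dt\lesssim\eps_1^2$. The contribution of $N$ is negligible, except for the cubic blocks with all three frequencies comparable to some $\nu\gtrsim\lambda$. These contribute $O(\eps_1^2t^{-1}(\lambda/\nu)^{1/8})$.
\end{proposition}

\begin{proof}
In a block of $\dot N$, $\dot\fb$ or $\dot\fa$, let $v_\mu$ be the input involving $v$, and let $\nu$ be the highest frequency among the other inputs. We place $v_\mu$ in $L^2$, which produces the factor $\rho=\rho(\mu,\lambda)$ of \eqref{ratio}. For $N$ itself, the highest frequency input plays the role of $v_\mu$. Then $\mu\gtrsim\lambda$ and $e_\mu/e_\lambda\lesssim(\mu/\lambda)^{7/8}$, so the bounds for $\dot N$ apply to $N$ as well.

\medskip
\textbf{Step 1: General terms in $\dot N$.} By Proposition~\ref{p:nf}(iii), $\mu,\lambda\lesssim\nu$. We place $u_\nu$ in $L^p$ and apply Bernstein's inequality to the output. By \eqref{ratio},
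\begin{equation}\label{basic}
\sum_{\mu\lesssim\nu}\rho\,\lambda^{\frac12+\frac1p}\lesssim(\lambda/\nu)^{\frac1{16}}\,\nu^{\frac12+\frac1p}.
\end{equation}
So the terms of order $n$ contribute $(C\eps_1\jt^{-1/2})^{n-2}\sum m_\nu$. This is $O(\eps_1^2)$, and it is negligible for $n\ge4$.

\medskip
\textbf{Step 2: Cubic terms in $\dot N$.} Let the inputs be $v_\mu,u_\nu,u_{\nu'}$, with $\nu'\le\nu$.

If $\nu'\ll\nu$, then $\mu\approx\nu$, and we place the product of $u_\nu$ and $u_{\nu'}$ in $L^p$. Integrating $\varpi^{-1}$ against the kernel costs $(1+\nu'/\lambda)^{17/32}$. Proposition~\ref{p:nf}(ii) reduces this to $(\nu/\lambda)^{1/32}$, which is absorbed by \eqref{basic}. The contribution is $O(Z_{\nu',\nu})$, and the sum is negligible.

If $\nu'\approx\nu$, we place both of these inputs in $L^\infty$. The contribution is
\[
\sum_{\mu\lesssim\nu}\rho\,\lambda^{\frac12}\min(1,\lambda/\mu)^{\frac12}\|u_\nu\|_\infty\|u_{\nu'}\|_\infty
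\lesssim\eps_1t^{-\frac12}(\lambda/\nu)^{\frac18}\nu^{\frac12}d_\nu\|u_\nu\|_\infty .
\]
Its sum over $\nu\gtrsim\lambda$ is bounded by the right side of \eqref{Theta}. This also proves the assertions about $N$.

\medskip
\textbf{Step 3: General terms in $\cT_{\dot\fb,\dot\fa}u$.} We need to bound $\lambda T_{\dot\fb}\uu_\lambda+\lambda^{1/2}T_{\dot\fa}\uu_\lambda$, and the same expression at neighboring frequencies. Take a block of order $n$ of the coefficients, with output frequency $\lambda'\lesssim\min(\lambda,\Lambda)$. Including the powers of $\lambda$, it has size $\lambda\Lambda^{-1/2}+\lambda^{1/2}$. We apply Bernstein's inequality to this block. This gives a factor $(\lambda')^{1/p}$, which can be summed in $\lambda'$.

If $\nu\ge\lambda$, then $\mu\lesssim\nu$. We place $u_\nu$ in $L^p$ and $\uu_\lambda$ in $L^\infty$, and use \eqref{basic}. If $\nu<\lambda$, then $\mu\lesssim\lambda$. We place $\uu_\lambda$ in $L^p$, and use $\sum_{\mu\lesssim\lambda}\rho\,(\lambda/\mu)^{\beta/16}\lesssim1$. In both cases the total is at most $(C\eps_1\jt^{-1/2})^{n-1}\sum m_\nu$. This is $O(\eps_1^2)$, and it is negligible for $n\ge3$.

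\medskip
\textbf{Step 4: Quadratic coefficients with $\nu\gtrsim\lambda$.} Here $\mu\lesssim\nu$, and $\mu\approx\nu$ if $\nu\gg\lambda$. Since $\fa\in\cM^0_1$, the terms involving $\dot\fa$ have all the properties used in Step 2. For $\dot\fb$ we use \eqref{products} and the $L^2$ boundedness of $H$. The contribution is
\[
\lesssim\sum_{\nu\gtrsim\lambda}\lambda\nu^{-\frac12}\rho(\nu,\lambda)\|u_\nu\|_\infty\|u_\lambda\|_\infty .
\]
For $\lambda\ge1$ we have $g_\nu\lesssim g_\lambda$, and therefore
\[
\lambda\nu^{-\frac12}\rho(\nu,\lambda)\,d_\lambda\lesssim(\lambda/\nu)^{\frac34-\beta}\nu^{\frac12}d_\nu .
\]
As $\beta\le\frac34$, this is consistent with \eqref{Theta}. For $\lambda<1$ the sum is $O(\eps_1^2\lambda/t)$.

\medskip
\textbf{Step 5: Quadratic coefficients with $\nu\ll\lambda$.} Here $\mu\lesssim\lambda$. By \eqref{products}, the coefficient of $\uu_\lambda$ is a sum of terms $O(\lambda\mu^{-1/2})\,\vv_\mu\uu_\nu$ and, if $\mu\approx\nu$, of their Hilbert transforms. For the products, Bernstein's inequality for $\vv_\mu$ gives a contribution $\rho\,(\lambda/\mu)^{\beta/16}Z_{\nu,\lambda}$. The sum over $\mu$ and $\nu$ is negligible.

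For the Hilbert transforms the paraproduct is an ordinary product, and $H$ acts through a kernel of size $O(\nu(1+\nu|y|)^{-1})$. The part $|y|\le cr_\nu$ is treated as above, with a harmless factor $\log(2+\nu r_\nu)$. The part $|y|>cr_\nu$ is bounded pointwise by $r_\nu^{-1/2}\|v_\mu\|_2\|u_\nu\|_\infty$. We then place $\uu_\lambda$ in $L^2$, and obtain
\[
\sum_{\nu\ll\lambda}\lambda\nu^{-\frac12}r_\nu^{-\frac12}\rho(\nu,\lambda)\cdot\eps_1d_\nu t^{-\frac12}\cdot\eps_1e_\lambda\lesssim\eps_1^2q_\lambda t^{-1}.
\]
This proves \eqref{Theta}. The bound on $I_T$ follows, since $\sum\nu^{1/2}d_\nu^2\lesssim1$.
\end{proof}

\subsection{A long time Strichartz estimate}

\begin{proposition}\label{p:long}
For $\lambda\ge1$ and $1\le T\le t_\lambda$,
\[
\|u_\lambda\|_{L^2(I_T;L^\infty)}\lesssim\eps_1d_\lambda(T/t_\lambda)^\kappa .
\]
\end{proposition}

\begin{proof}
Let $z=(t_\lambda/T)^{1/2}$. On $I_T$ we have
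\begin{equation}\label{z}
t^{-\frac12}\approx z\lambda^{-\frac34-2\beta},\qquad1\le z\le\lambda^3,\qquad g_\mu+\log(2+t)\lesssim\lambda^{C\delta}\quad\text{for all }\mu .
\end{equation}
Let $\fb_0=\fb(t,0)$ and $M=z+\lambda^{-\beta}z^2$, so that $M\lesssim z^{2-\kappa}$. We claim that
\begin{equation}\label{inner}
\lambda|\fb-\fb_0|+\lambda^{\frac12}|\fa|\lesssim\eps_1^2M/t\qquad\text{for }|x|\le Cr_\lambda .
\end{equation}

Assume this for now. By Lemma~\ref{l:fixed}b), in the region $|x|\ge Cr_\lambda$ the function $\lambda\uu_\lambda$ has $L^2$ norm $\lesssim\eps_1e_\lambda\lambda^{-2\beta}z^2$. There we bound the coefficients by \eqref{crude}. Together with \eqref{local}, Lemma~\ref{l:B} and Proposition~\ref{p:source}, this gives
\[
\|(\D_t+\fb_0\D_x+i|D|^{\frac12})u_\lambda\|_{L^1(I_T;L^2)}\lesssim M\eps_1e_\lambda .
\]
Divide $I_T$ into $O(M)$ intervals on which this norm is $O(\eps_1e_\lambda)$, and apply \eqref{str} on each. By H\"older's inequality in time,
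\[
\|u_\lambda\|_{L^2(I_T;L^\infty)}\lesssim(MT)^{\frac14}\lambda^{\frac38}\eps_1e_\lambda=(M/z^2)^{\frac14}\eps_1d_\lambda,
\]
as required.

We now prove \eqref{inner}, omitting powers of $\eps_1$. If $\mu\ll\lambda$ and $|x|\le Cr_\lambda$, then Lemma~\ref{l:fixed}b) and \eqref{boot} give
\begin{equation}\label{low}
|\uu_\mu(x-y)|\lesssim\lambda^{C\delta}l_\mu t^{-1}+d_\mu t^{-\frac12}(|y|/r_\mu)^{\frac12}\lesssim\lambda^{C\delta}l_\mu t^{-1}(1+\mu|y|)^{\frac12}.
\end{equation}
Each of the bounds below is $\lesssim M/t$ by \eqref{z}.

\smallskip
\emph{a) The coefficient $\fa$.} Blocks with $\ul\gtrsim\lambda$ contribute $O(t^{-1})$ to $\lambda^{1/2}|\fa|$. In the other blocks we apply \eqref{low} to the lowest frequency input, and obtain $\lambda^{1/2+\beta+C\delta}t^{-3/2}$.

\smallskip
\emph{b) Terms of order $n\ge3$ in $\fb$.} At output frequency $\lambda'$, subtracting the value at $x=0$ gains $\min(1,s)$ by the mean value theorem, where $s=\lambda'r_\lambda$. Blocks with $\ul\gtrsim\lambda$ then contribute $O(t^{-3/2})$ to $\lambda|\fb-\fb_0|$. In the other blocks we assign $\Lambda^{-1/2}$ to the highest frequency input. To the lowest one, $u_\mu$, we apply the first bound in \eqref{low}. The kernel has scale $\min(\lambda',\mu)^{-1}$, and $\lambda'r_\mu=s(\lambda/\mu)^{1/2}$. So we obtain
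\[
\lambda^{1+C\delta}t^{-1}\min(1,s)\Big(l_\mu t^{-1}+d_\mu t^{-\frac12}s^{-\frac12}(\mu/\lambda)^{\frac14}\Big).
\]
The sum over $\lambda'\lesssim\Lambda$ costs at most a logarithm. Summing also over $\mu\ll\lambda$, we get $\lambda^{C\delta}(\lambda^{1+\beta}t^{-2}+\lambda^{3/4}t^{-3/2})$.

\smallskip
\emph{c) The products in \eqref{products}.} We use \eqref{low} for frequencies $\ll\lambda$, and \eqref{boot} for the others. According as none, one or both of the frequencies are $\ll\lambda$, the contribution is
\[
t^{-1},\qquad\lambda^{\frac14+\beta+C\delta}t^{-\frac32},\qquad\lambda^{1+2\beta+C\delta}t^{-2}.
\]

\smallskip
\emph{d) The terms $H\Im G$ in \eqref{products}.} By \eqref{plane}, $\Im G$ vanishes on plane waves. So Lemma~\ref{l:fixed}c) gives
\[
\|\Im G\|_\infty\lesssim\mu^{-\frac12}d_\mu t^{-\frac12}\min\big(d_\mu t^{-\frac12},\ \lambda^{C\delta}l_\mu t^{-1}\big).
\]
The operator $H$ acts through a kernel $\mathsf k$ with $|\mathsf k^{(j)}(y)|\lesssim(\mu^{-1}+|y|)^{-1-j}$. The function $x'\mapsto\mathsf k(x-x')-\mathsf k(-x')$ has $L^1$ norm $O(\log(2+\mu t))$. For $\mu\gtrsim\lambda$ we replace the minimum by the geometric mean and sum in $\mu$. This yields $\lambda^{C\delta}t^{-1}(\lambda^{1/4+\beta}t^{-1/2})^{1/2}$.

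Now let $\mu\ll\lambda$. In the region $|x'|\le cr_\mu$, Lemma~\ref{l:fixed}b) applies to both factors of $G$, and we recover the last bound in c). In the region $|x'|\ge cr_\mu$, the kernel difference has $L^1$ norm $O(r_\lambda/r_\mu)$. This part contributes
\[
\lambda^{\frac12+C\delta}t^{-\frac32}\sum_{\mu\ll\lambda}d_\mu l_\mu\lesssim\lambda^{\frac12+\beta+C\delta}t^{-\frac32}.
\]
This completes the proof of \eqref{inner}.
\end{proof}

\section{The energy estimates}\label{s:ee}

For a real weight $\chi(t,x)$ define
\[
E_\chi(w)=\int\chi\,\mathsf e\,dx,\qquad\mathsf e=|w|^2+\fa(\Re w)^2 .
\]
Write $\tilde w=w+\fa\Re w$. If $D_tw+i|D|^{1/2}\tilde w=F$, then
\begin{equation}\label{identity}
\frac d{dt}E_\chi(w)=\int(D_t\chi+\fb_x\chi)\,\mathsf e+\chi D_t\fa\,(\Re w)^2+2\chi\Re(\bar{\tilde w}F)+2\Re\tilde w\,[\chi,|D|^{\frac12}]\Im w\ dx .
\end{equation}
Take $\chi=1$ and use \eqref{local}. Since $E_1(w)\approx\|w\|_2^2$, we get
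\begin{equation}\label{ee}
\Big|\frac d{dt}E_1(w_\lambda)^{\frac12}\Big|\lesssim\cB\|w_{\approx\lambda}\|_2+\|f_\lambda\|_2 .
\end{equation}

\begin{proposition}\label{p:ee}
We have $\|u_\lambda\|_2\lesssim\eps e_\lambda g_\lambda$ and $\|v_\lambda\|_2+\lambda\|Lu_\lambda\|_2\lesssim\eps l_\lambda g_\lambda$. Consequently,
\begin{equation}\label{first}
\|u_\lambda\|_\infty\lesssim\eps d_\lambda g_\lambda\jt^{-\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
We integrate \eqref{Theta}, and use Proposition~\ref{p:long} on each dyadic time interval. The sum over these intervals is geometric, so
\[
\int_0^{\min(t_\lambda,T_*)}\Theta_\lambda\,dt\lesssim\eps_1^2\Big(1+q_\lambda^\kappa\log t_\lambda+\sum_\nu\nu^{\frac12}d_\nu^2\Big)\lesssim\eps_1^2 .
\]
On each later dyadic interval the integral of $\Theta_\lambda$ is $O(\eps_1^2)$, while $g_\lambda$ grows geometrically. With Lemma~\ref{l:B}, this gives
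\[
\int_0^t(\cB+\Theta_\lambda)\,g_\lambda\,dt'\lesssim\eps_1^2g_\lambda(t).
\]
Now apply \eqref{ee} to \eqref{u-eq} and \eqref{v-eq}, and use Lemma~\ref{l:data}. We obtain the bounds for $u_\lambda$ and $v_\lambda$, with constant $\eps+\eps_1^3\lesssim\eps$. The bound for $Lu_\lambda$ follows from \eqref{L}. Finally, \eqref{first} follows from Lemma~\ref{l:fixed}a) for $t\ge1$, and from Bernstein's inequality for $t\le1$.
\end{proof}

This proves Proposition~\ref{p:boot} for $v$. It also proves it for $u_\lambda$ when $t\le t_\lambda$, since then $g_\lambda\approx1$.

\section{Thin sectors and long time pointwise bounds}\label{s:long}

It remains to remove the factor $g_\lambda$ from the two bounds for $u_\lambda$ when $t\ge t_\lambda$. Fix $\lambda$ and $T\ge t_\lambda$, and now put $z=(T/t_\lambda)^{1/2}$. On $I_T$ we have
\begin{equation}\label{late}
g_\lambda\approx z^{2\delta},\qquad T\ge z^2,\qquad l_\lambda t^{-1}\lesssim z^{-1}d_\lambda t^{-\frac12}.
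\end{equation}
Let $\chi_0\ge0$ be a bump function with integral one. For a velocity $V$ with $|V|\approx\lambda^{-1/2}$, we use the weight
\begin{equation}\label{sector}
\chi=\chi_0\Big(\frac{x/t-V}{h}\Big),\qquad h=\theta\,k_\lambda^{-1}\lambda^{-\frac12},\qquad cz^{-\frac12}\le\theta\le c .
\end{equation}

\subsection{Approximate conservation of energy}

\begin{proposition}\label{p:sector}
Let $\chi=1$, or let $\chi$ be as in \eqref{sector}. Then, with $\kappa_0=\kappa_0(\beta)>0$ and uniformly in $\theta$,
\[
\int_{I_T}\Big|\frac d{dt}E_\chi(u_\lambda)\Big|\,dt\lesssim\eps^2e_\lambda^2z^{-\kappa_0}.
\]
\end{proposition}

\begin{proof}
We use \eqref{identity} and \eqref{local}.

\medskip
\textbf{A. Terms with derivatives of $\chi$.} We have $\chi_t=-(x/t)\chi_x$. Between functions of frequency $\lambda$, a Taylor expansion of the kernel gives
\[
[\chi,|D|^{\frac12}]=i\chi_x\Omega'(D)+O_{L^2\to L^2}(\lambda^{-\frac32}\|\chi_{xx}\|_\infty).
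\]
So the leading terms combine into $-t^{-1}\Re\int\chi_x\bar u_\lambda Lu_\lambda\,dx$. The terms containing $\fb$ or $\fa$ are bounded using \eqref{crude}. By Proposition~\ref{p:ee}, the total is
\[
\lesssim\eps^2e_\lambda^2g_\lambda^2\Big(\frac{k_\lambda\lambda^{-1}+\log(2+t)+\lambda^{-\frac12}}{t\cdot ht}+\frac{\lambda^{-\frac32}}{(ht)^2}\Big).
\]
Here $ht\approx\theta z^2k_\lambda\lambda^{-1}$, and the numerator of the first fraction is $\lesssim g_\lambda k_\lambda\lambda^{-1}$. So the expression is $\lesssim\eps^2e_\lambda^2g_\lambda^3\,t^{-1}(\theta z)^{-2}$, which is acceptable.

\medskip
\textbf{B. Negligible terms.} Since $T^{-\kappa}\le z^{-2\kappa}$ and $\eps_1^4\le\eps^2$, Lemma~\ref{l:B} and Proposition~\ref{p:source} dispose of all other terms but one. That term is the sum of the integrals
\[
2\Re\int\chi\,\mathcal Q\,dx,\qquad\mathcal Q=\bar u_\lambda\,P_\lambda N_{\vec\lambda}(u,u,u),\qquad\lambda_1\approx\lambda_2\approx\lambda_3\approx\nu\gtrsim\lambda .
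\]
Here we have also used $\|\fa\|_\infty\lesssim T^{-1}$ to replace $\tilde u_\lambda$ by $u_\lambda$.

\medskip
\textbf{C. Balanced cubic terms.} We know that $\|\mathcal Q\|_1\lesssim\eps_1^4e_\lambda^2t^{-1}(\lambda/\nu)^{1/8}$. By interpolation it suffices to prove
\begin{equation}\label{goal}
\Big|\Re\int\chi\,\mathcal Q\,dx\Big|\lesssim\eps_1^4e_\lambda^2t^{-1}(\nu/\lambda)^Cz^{-\kappa}.
\end{equation}
So we ignore powers of $\nu/\lambda$. Let $U$ be the sum of the $u_\mu$ with $\lambda\lesssim\mu\lesssim\nu$; then $\mathcal Q$ is a quartic form in $U$. We first replace $\mathcal Q$ by its average
\[
\mathcal Q^\flat(x)=\frac1{y_0}\int_0^{y_0}\mathcal Q(x+y)\,dy,\qquad y_0=z^{\frac18}\lambda^{-1}.
\]
The error is at most $y_0\|\chi_x\|_\infty\|\mathcal Q\|_1\lesssim z^{-1}\|\mathcal Q\|_1$. The kernel $K$ of $\mathcal Q^\flat$ satisfies
\[
\int(1+\lambda|y|)^{\frac14}\,d|K|\lesssim\lambda^{\frac12}z^{\frac1{32}}.
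\]

Next we replace the four factors $U(x-y_j)$ by $e^{-i\xi_xy_j}U(x)$, one at a time. At each step we bound the difference by \eqref{freeze}, two of the other factors in $L^2$, and the last one in $L^\infty$. By \eqref{late} and $\lambda^{1/2}d_\lambda^2\lesssim1$, the error in $L^1$ is
\[
\lesssim\eps_1^4e_\lambda^2t^{-1}z^{\frac1{32}}(g_\lambda/z)^{\frac18}.
\]

We are left with the value of $\mathcal Q^\flat$ on a plane wave of frequency $\xi_x$ and amplitude $|U(x)|$. This value is zero unless $|\xi_x|\approx\lambda$. On such a plane wave, $\mathcal Q$ is the sum of a constant and of terms with frequencies $\pm2\xi_x$ and $-4\xi_x$. The constant is purely imaginary, by Proposition~\ref{p:nf}(iv). For the other terms, the average gains $(\lambda y_0)^{-1}$. So the real part is $O(z^{-1/8}\lambda^{1/2}|U(x)|^4)$, and \eqref{goal} follows.
\end{proof}

\subsection{The proof of Proposition~\ref{p:boot}}
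Take $\chi=1$ in Proposition~\ref{p:sector}, and sum over $T=2^jt_\lambda$, $j\ge0$. Together with Proposition~\ref{p:ee} at time $t_\lambda$, this gives $\|u_\lambda\|_2\lesssim\eps e_\lambda$.

We turn to the pointwise bound. Outside the region $|x|\approx r_\lambda$, it follows from Lemma~\ref{l:fixed}b), Proposition~\ref{p:ee} and \eqref{late}. So fix $|V|\approx\lambda^{-1/2}$, and let
\[
\gamma(t)=t^{\frac12}|u_\lambda(t,Vt)| .
\]
By \eqref{first}, $\gamma\lesssim\eps d_\lambda g_\lambda$. By Lemma~\ref{l:fixed}d), for $t\in I_T$ and $x$ in the support of the weight \eqref{sector},
\[
\big|t^{\frac12}|u_\lambda(t,x)|-\gamma(t)\big|\lesssim\eps d_\lambda g_\lambda(z^{-1}+\theta^{\frac12})\lesssim\eps d_\lambda g_\lambda\theta^{\frac12}.
\]
Since also $\|\fa\|_\infty\lesssim z^{-2}$, it follows that
\[
h^{-1}E_\chi(u_\lambda)=\gamma^2+O\big(\eps^2d_\lambda^2g_\lambda^2\theta^{\frac12}\big).
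\]
We have $hd_\lambda^2=\theta e_\lambda^2$. So Proposition~\ref{p:sector} gives, for $t\in I_T$,
\[
|\gamma^2(t)-\gamma^2(T)|\lesssim\eps^2d_\lambda^2\big(\theta^{-1}z^{-\kappa_0}+z^{4\delta}\theta^{\frac12}\big).
\]
We may assume $\kappa_0\le1$, and we choose $\theta=cz^{-\kappa_0/2}$. The right side is then $\lesssim\eps^2d_\lambda^2z^{-\kappa}$, which is summable over $T=2^jt_\lambda$. Since $\gamma(t_\lambda)\lesssim\eps d_\lambda$, we conclude that $\gamma(t)\lesssim\eps d_\lambda$ for all $t\in[t_\lambda,T_*]$. This proves Proposition~\ref{p:boot}, and with it Theorem~\ref{t:main}. \qed

\end{document}
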